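\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Lop}{\mathcal{L}}
\newcommand{\Rem}{\mathcal{R}}
\newcommand{\err}{\mathfrak{e}}
\newcommand{\tP}{\widetilde{\Psi}}
\newcommand{\adj}{\operatorname{adj}}

\begin{document}
\title{Stable singularity formation for relativistic membranes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Relativistic strings in the plane form swallowtail singularities, as
d'Alembert's formula shows. Eggers, Hoppe and their collaborators predicted
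the same behavior for membranes, that is, for timelike minimal hypersurfaces
of higher dimension, where no such formula exists. We prove stable singularity
formation for membranes of every dimension, without symmetry assumptions.
We call a singularity a front singularity if the position and normal of the
membrane stay smooth along the normal trajectories and together remain an
immersion. We show that the data forming such a singularity are an open set,
which contains the round sphere. For an open and dense subset of these data,
the first singularity is a single point with the predicted $4/3$ profile,
and the membrane has a unique smooth continuation through it. We also obtain
stable blowup of the density for the Chaplygin gas with vorticity.
The proofs adapt the scheme of Christodoulou and of
Speck--Holzegel--Luk--Wong to equations that are not genuinely nonlinear.
\end{abstract}

\maketitle
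\tableofcontents

\section{Introduction}

A timelike hypersurface of Minkowski space $\R^{1+(d+1)}$ with vanishing mean
curvature is the history of a $d$-dimensional \emph{relativistic membrane}.
Where it is a graph $x^{d+1}=\Phi(t,x^1,\dots,x^d)$, it solves the
quasilinear wave equation
\begin{equation}\label{E:GRAPH}
\partial_\alpha\bigg(\frac{\partial^\alpha\Phi}
{\sqrt{1+\partial^\beta\Phi\,\partial_\beta\Phi}}\bigg)=0 .
\end{equation}
Two kinds of singular solutions are classical. A round sphere released from
rest shrinks to a point. When $d=1$, the equation reduces to the linear wave
equation, and every closed string becomes singular, typically through the
birth of a swallowtail; see Nguyen and Tian \cite{NT}.

For $d\ge2$ there is no such reduction. Using self-similar expansions,
Eggers and Hoppe \cite{EH} and Eggers, Hoppe, Hynek and Suramlishvili
\cite{EHHS} argued that swallowtails are again the typical singularities.
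To our knowledge it has remained open whether \emph{any} singularity of a
membrane with $d\ge2$ survives perturbations that break the symmetry, and
even whether all membranes close to the round sphere become singular.
In this article we answer both questions affirmatively. We also identify the
generic singularity within the class we treat, and we continue the solution
through it.

\subsection{Summary of the main results}

Let $\Sigma$ be a closed, connected, oriented $d$-manifold. We describe the
membrane at time $t$ by an immersion $X(t,\cdot):\Sigma\to\R^{d+1}/\Gamma$
with unit normal $n$. Here $\Gamma$ is a discrete group of translations,
which is trivial for closed membranes and a lattice in $\R^d$ for periodic
graphs. We label points by following the normal trajectories:
\[
\partial_tX=vn,\qquad v=\sin\varphi,\qquad \mu:=\cos\varphi .
\]
A \emph{datum} consists of a smooth immersion $X(0,\cdot)$ and a smooth
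function $\varphi(0,\cdot)$ with $|\varphi|<\pi/2$. Its \emph{lifespan} $T_*$
is the maximal time of existence of the smooth timelike solution.

\begin{definition}[\textbf{Front singularities}]\label{D:FRONT}
A datum \emph{forms a front singularity} if $T_*<\infty$, the maps
$X,n,\varphi$ extend smoothly to $[0,T_*]\times\Sigma$, and the pair
$(X,n)(T_*,\cdot)$ is an immersion. The \emph{singular set} is
$\mathcal S:=\{\mu(T_*,\cdot)=0\}$. The \emph{corank} of a point of
$\mathcal S$ is the dimension of $\ker dX$ there. The singularity is
\emph{nondegenerate} if $\mathcal S$ is a single point, of corank one, at
which the Hessian of $\mu(T_*,\cdot)$ is positive definite.
\end{definition}

See Theorems~\ref{T:STABLE}, \ref{T:GENERIC} and \ref{T:CONT} and
Corollary~\ref{C:EXAMPLES} for the precise statements.

\begin{quote}
\textbf{Rough statement of the main results.}
In every dimension, the data that form a front singularity are an open set.
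This set contains the round sphere, as well as periodic data for
\eqref{E:GRAPH}. At the singularity the membrane reaches the speed of light,
and its curvature blows up like $(T_*-t)^{-1}$. For an open and dense subset
of these data the singularity is nondegenerate, and the membrane has a
cross section of the form $|x|^{4/3}$. In that case the solution has a
unique smooth continuation past $T_*$, in which the singular point opens
into a $(d-1)$-sphere moving at the speed of light.
\end{quote}

Thus the occurrence of a singularity near the round sphere is stable, while
its collapse to a point is not.

\begin{remark}[\textbf{What we do not prove}]
We do not claim that every closed membrane becomes singular, or that every
singularity is a front singularity. Our continuation theorem is local in time
and requires corank one. The stability theorem has no restriction on the corank.
\end{remark}

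\begin{remark}[\textbf{The Chaplygin gas}]
The same estimates give stable blowup of the density for the compressible
Euler equations with $p=-1/\rho$, without symmetry or irrotationality;
see Appendix~\ref{A:CHAP}.
\end{remark}

\subsection{Overview of the analysis}

Our plan comes from the work of Speck, Holzegel, Luk and Wong \cite{SHLW} on
shocks near plane waves, which builds on Christodoulou's monograph \cite{Ch}.
One first finds coordinates in which a symmetric singular solution stays
smooth, so that the singularity is only the degeneration of the coordinate
map, at a linear rate in time. For a perturbed solution, one lets the
top-order energies blow up, but with an exponent that \emph{does not depend
on the number of derivatives}. One then descends, gaining one power for each
derivative given up, until the energies are bounded.

In \cite{SHLW} the degeneration is the crossing of characteristics, and
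\eqref{E:GRAPH} is singled out there as the exceptional equation to which the
argument does not apply. We use the normal trajectories instead.
In these coordinates the membrane solves
\begin{equation}\label{E:SYS}
\partial_tX=vn,\qquad \partial_tn=-\D\varphi,\qquad
\partial_t\varphi=-\D\cdot n ,
\end{equation}
where $\D$ is $\mu$ times the tangential gradient $\nabla$. The proof rests on
three observations.

\begin{enumerate}
\item Although $\nabla$ blows up when $\mu$ vanishes, the coefficients of
$\D$ are polynomials in $n$ and $dX$. Hence \eqref{E:SYS} makes sense at the
singularity, and the last two equations are symmetric hyperbolic.

\item The coefficients contain $dX$, which seems to cost a derivative.
Alinhac's good unknown \cite{Al} and the conservation of energy remove this
loss. The price is a factor $|dX^{-1}|$, and its coefficient is independent of
the order of differentiation.

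\item Small principal radii of curvature move at almost unit speed.
So $|dX^{-1}|$ is bounded by the inverse of the remaining time, however many
radii vanish at once.
\end{enumerate}

The same commuted equations let us solve \emph{away} from a singular
hypersurface, starting from an approximate solution of infinite order. This
device is familiar from weakly hyperbolic equations \cite{Ol}. Solving
backward gives the genericity theorem, and solving forward gives the
continuation.

\subsection{Symmetric singular solutions}\label{SS:EX}

\emph{The sphere.} Let $\Sigma=S^d$, $X=R(t)\sigma$ and $n=\sigma$, where
\[
\dot R=\sin\varphi,\qquad \dot\varphi=-d\,R^{d-1},\qquad
R(0)=1,\quad\varphi(0)=0 .
\]
Then $\mu=R^d$, and $R$ vanishes at the time
$\int_0^1(1-R^{2d})^{-1/2}\,dR$. The ODE is smooth there and $n$ is the
identity. So this is a front singularity, of corank $d$.

\emph{A periodic graph.} In the $(x^1,x^{d+1})$-plane, consider a string with
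$n=(\sin\vartheta,\cos\vartheta)$ and
$\partial_\sigma X=\mu(\cos\vartheta,-\sin\vartheta)$. Equations
\eqref{E:SYS} reduce to $\varphi_t=-\vartheta_\sigma$ and
$\vartheta_t=-\varphi_\sigma$. We take
\[
\varphi=-2\cos\sigma\sin t,\qquad \vartheta=2\sin\sigma\cos t,
\]
and multiply the string by a flat torus. The function $\mu$ first vanishes
when $\sin t=\pi/4$, at $\sigma=0,\pi$. There $\vartheta_\sigma\ne0$, so this
is a front singularity. At that time $|\vartheta|<\pi/2$ everywhere. Started
shortly beforehand, the solution is therefore a periodic graph with bounded
slope.

\subsection{Comparison with previous work}

\subsubsection{Membranes}
We refer to Hoppe \cite{Ho} for the background and for the gauge used here.
Small perturbations of a plane are global, by Brendle \cite{Br} and Lindblad
\cite{Li}. Singularities of strings were analyzed in \cite{NT,JNO}.
For $d\ge2$, the rigorous singularity results that we know assume symmetry.
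Wong \cite{Wo} ruled out global axially symmetric solutions and studied their
limiting geometry. Yan \cite{Ya} studied radial perturbations of explicit
self-similar solutions. Bahouri, Marachli and Perelman \cite{BMP} constructed
equivariant blowup solutions asymptotic to the Simons cone. The $4/3$ profile
and its relation to caustics are due to \cite{EH,EHHS}. The language of fronts
and generating functions is standard \cite{Ar}.

\subsubsection{Shocks}
The theory of multidimensional shock formation has advanced considerably
since \cite{Ch,SHLW}; see for example \cite{SV,AS,KWYY}. These works rely on
genuine nonlinearity, which \eqref{E:GRAPH} and the Chaplygin gas lack.
Our solutions leave the region of hyperbolicity at time $T_*$. They therefore
have no bearing on Majda's conjecture \cite{Ma} about linearly degenerate
systems, to which a counterexample has been announced in \cite{CE}.

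\section{Geometric Setup}

\subsection{Notational conventions}
We fix a Riemannian metric on $\Sigma$, with volume form $d\sigma$, and use
oriented local coordinates in which $d\sigma$ is Lebesgue measure. The symbol
$d$ denotes the differential along $\Sigma$. Indices $a,b$ refer to
$\R^{d+1}$, and repeated indices are summed.

We fix finitely many smooth vectorfields spanning $T\Sigma$ and add
$\partial_t$ to them. $Z^\alpha$ denotes a string of $|\alpha|$ of these
vectorfields, and $|f|_k^2:=\sum_{|\alpha|\le k}|Z^\alpha f|^2$. In norms,
$X$ is measured by its difference from a fixed smooth map in its homotopy
class. A smooth function is \emph{flat} on a hypersurface if all its
derivatives vanish there.

\subsection{The equations and the constraints}
A \emph{state} is an array $\Psi=(X,U)$ with $U=(\varphi,n,h)$, where $h$ is
a scalar. Let $F$ be the square matrix with columns
$n,\partial_1X,\dots,\partial_dX$. We number the rows of its adjugate and of
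its inverse from $0$ to $d$, and set
\[
J:=e^{-h}\det F,\qquad
\D_a:=e^{-h}\sum_{i=1}^d(\adj F)^i_a\,\partial_i,\qquad
\nabla_a:=\sum_{i=1}^d(F^{-1})^i_a\,\partial_i .
\]
These do not depend on the choice of coordinates. By a \emph{solution} we
mean a smooth $\Psi$ that satisfies \eqref{E:SYS}, the equation
$\partial_th=0$, and the constraints
\begin{equation}\label{E:CON}
|n|=1,\qquad n\cdot dX=0,\qquad J=\mu .
\end{equation}
We write the equations for $U$ as
\begin{equation}\label{E:LOP}
\Lop U=0,\qquad \Lop:=\partial_t+M^a\D_a .
\end{equation}
The matrices $M^a$ are constant and symmetric, and $M^a\xi_a$ has operator
norm $|\xi|$.

A point is \emph{regular} if $\mu\ne0$ there. At regular points $X(t,\cdot)$
is an immersion, $\nabla$ is its tangential gradient, and $\D=\mu\nabla$.
With $H:=\nabla\cdot n$, the last equation in \eqref{E:SYS} reads
$\partial_tv=-(1-v^2)H$. This is the vanishing of the mean curvature of
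$(t,X)$. Conversely, every normal motion satisfies $\partial_tn=-\nabla v$ and
$\partial_t\,dA=vH\,dA$, where $dA$ is the area form. For a membrane, the
energy density $e^hd\sigma:=dA/\mu$ is therefore independent of $t$. So
regular solutions are exactly membranes parametrized by normal trajectories,
and a datum determines $\Psi(0)$.

\begin{lemma}[\textbf{Propagation of the constraints}]\label{L:CON}
Suppose that $\Psi$ is smooth, that it satisfies \eqref{E:CON} at $t=0$, and
that its errors in \eqref{E:SYS} and in $\partial_th=0$ are flat at $t=0$.
Then its errors in \eqref{E:CON} are flat at $t=0$.
\end{lemma}

\begin{proof}
The identity $(\adj F)F=(\det F)I$ gives $n\cdot\D f=0$ and
$\partial_jX\cdot\D f=J\partial_jf$. Modulo flat functions we obtain first
$\partial_t|n|^2=0$, and then
\[
\partial_t(n\cdot\partial_jX)=(\mu-J)\partial_j\varphi,\qquad
\partial_t(J-\mu)=-e^{-h}(\adj F)^0\cdot\D\varphi .
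\]
Apply $F\adj F=(\det F)I$ to $\D\varphi$ and pair with $n$. This gives
\[
|n|^2(\adj F)^0\cdot\D\varphi
=-\sum_{i=1}^d(n\cdot\partial_iX)\,(\adj F)^i\cdot\D\varphi .
\]
Thus $n\cdot dX$ and $J-\mu$ solve a linear ODE with flat source and zero data.
\end{proof}

\subsection{The local theory at regular points}\label{SS:LOCAL}
Near a regular point the membrane is a graph solving the strictly hyperbolic
equation \eqref{E:GRAPH}, and $\Psi$ is recovered by integrating an ODE.
The induced metric is $-\mu^2dt^2+|dX|^2$. Hence a hypersurface
$\{t=\theta(\sigma)\}$ is spacelike exactly when $|\D\theta|<1$.

We use the following standard consequences \cite{Ma}, at regular points only.
Smooth Cauchy data on a spacelike hypersurface launch a unique smooth
solution. It obeys the domain of dependence property, and it depends
continuously on the data, with a fixed loss of derivatives. It can be continued
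as long as $|\mu|^{-1}$ and $\|\Psi\|_{C^4}$ stay bounded.

\section{Sharp Estimates for the Principal Radii}

We say that a state satisfying \eqref{E:CON} has \emph{front constant at most
$A$} if
\[
|\xi|\le A\big(|dX\,\xi|+|dn\,\xi|\big)\qquad\text{for all }\xi\in T\Sigma .
\]
Differentiating $n\cdot dX=0$ shows that the form $dn\cdot dX$ is symmetric.
So the image of $(dX,dn)$ is a Lagrangian subspace of $n^\perp\oplus n^\perp$.
There are therefore an orthonormal basis $e_i$ of $n^\perp$ and a basis $\xi_i$
of $T_\sigma\Sigma$ such that
\begin{equation}\label{E:NF}
dX\,\xi_i=\sin\beta_i\,e_i,\qquad dn\,\xi_i=\cos\beta_i\,e_i .
\end{equation}
The \emph{principal radii} $r_i:=\tan\beta_i\in\R\cup\{\infty\}$ depend
continuously on the state, as an unordered tuple. Their reciprocals
$\kappa_i$ are the principal curvatures. The $\xi_i$ are orthonormal for
$|dX|^2+|dn|^2$. If the front constant and the $C^1$ norm of $\Psi$ are at
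most $A$, it follows that
\begin{equation}\label{E:MURAD}
|\mu|\approx\prod_i|\sin\beta_i|,\qquad
|F^{-1}|\le C\big(1+\max_i|\kappa_i|\big),
\end{equation}
with constants depending only on $A$.

For a positive function $\theta$ on $\Sigma$, we set
$\M_\theta:=\{0\le t\le\theta(\sigma)\}$.

\begin{definition}[\textbf{Controlled solutions}]
A solution is \emph{$A$-controlled} on $\M_\theta$ if $\mu>0$ there, if
$\theta$, the front constant and $\|\Psi\|_{C^2(\M_\theta)}$ are at most $A$,
and if $|\kappa_i|\le A$ at $t=0$.
\end{definition}

\begin{lemma}[\textbf{Small radii shrink at unit speed}]\label{L:RAD}
There are $r_0,C>0$, depending only on $A$, such that the following holds for
every $A$-controlled solution on $\M_\theta$. Wherever a principal radius
satisfies $|r|\le r_0$, it is Lipschitz in $t$ and
\begin{equation}\label{E:RAD}
\begin{gathered}
\partial_tr=v+O(r),\qquad |v|=1+O(r^2),\qquad
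\tfrac12\le|\partial_tr|\le2,\\
vr<0,\qquad \theta-t\le2|r| .
\end{gathered}
\end{equation}
Consequently $|F^{-1}|\le C(\theta-t)^{-1}$ on $\M_\theta$.
\end{lemma}

\begin{proof}
Fix $\sigma$. The curvatures are the eigenvalues of $\mathrm{II}:=dn\cdot dX$
relative to $g:=dX\cdot dX$. Arranged in increasing order, they are Lipschitz
in $t$. For almost every $t$,
\[
\partial_t\kappa=\partial_t\mathrm{II}(\xi,\xi)-\kappa\,\partial_tg(\xi,\xi)
\]
for some eigenvector $\xi$ with $g(\xi,\xi)=1$. The front constant gives
$|\xi|\le A(1+|\kappa|)$. From $\partial_tdX=v\,dn+n\,dv$ we get
$\partial_tg=2v\,\mathrm{II}$ and
$\partial_t\mathrm{II}(\xi,\xi)=v\kappa^2+O(|\xi|)$. Hence
$\partial_t\kappa=-v\kappa^2+O(1+|\kappa|)$, which is the first formula in
\eqref{E:RAD}. The second follows from $v^2=1-\mu^2$ and \eqref{E:MURAD}.
The third holds if $r_0$ is small. We also require $r_0<1/A$.

On a time interval where $|r|\le r_0$, neither $v$ nor $r$ vanishes. Suppose
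that $vr>0$ at some time in such an interval. Then $|r|$ decreases toward the
past, so $|r|\le r_0$ all the way down to $t=0$. This contradicts
$|\kappa(0)|\le A$. Thus $vr<0$, and $|r|$ decreases toward the future at a
rate of at least $1/2$. It does not vanish up to time $\theta$, so
$\theta-t\le2|r|$. The bound for $F^{-1}$ follows from \eqref{E:MURAD}.
\end{proof}

\section{The Structure of the Commuted Equations}

Let $\Psi$ be a solution and $\varrho$ a function such that
\begin{equation}\label{E:HYP}
\|\Psi\|_{C^2}\le A,\qquad 0<\varrho\le A,\qquad |F^{-1}|\le A\varrho^{-1}.
\end{equation}
Let $\Psi'$ be any smooth array, and let $\err$ collect its errors in the
evolution equations and in the constraint $J=\mu$. We write
$\tP=(\widetilde X,\widetilde U):=\Psi-\Psi'$. Let $m\ge2$ and $N:=2m-2$.
For $|\alpha|=N$ we define
\begin{equation}\label{E:GOOD}
\psi_\alpha:=Z^\alpha\widetilde X,\qquad V_\alpha:=Z^\alpha\widetilde U,\qquad
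W_\alpha:=V_\alpha-\psi_\alpha^b\nabla_bU ,
\end{equation}
\[
\E_\alpha:=|W_\alpha|^2+\varrho^{-2}|\psi_\alpha|^2,\qquad
\E:=\sum_{|\alpha|=N}\E_\alpha,\qquad
\Rem:=|\tP|_{N-1}+|\err|_N .
\]
In this section and the next two, \emph{constants $C$ depend only on $A$}.
Constants $C_N$ may also depend on $N$, $\|\Psi\|_{C^m}$ and
$\|\Psi'\|_{C^{N+2}}$.

\begin{lemma}[\textbf{The singular coefficient is independent of the order}]
\label{L:COM}
Under \eqref{E:HYP}, we have $|\tP|_N\le C_N(\E^{1/2}+|\tP|_{N-1})$ and
\begin{equation}\label{E:COM}
|\Lop W_\alpha|+\varrho^{-1}|\partial_t\psi_\alpha|
\le C\varrho^{-1}\E_\alpha^{1/2}+C_N\big(\E^{1/2}+\varrho^{-1}\Rem\big).
\end{equation}
\end{lemma}

\begin{proof}
Since $\partial(F^{-1})=-F^{-1}(\partial F)F^{-1}$, we have
\begin{equation}\label{E:NABLAU}
|\nabla U|\le C\varrho^{-1},\qquad |\Lop\nabla U|\le C\varrho^{-2}.
\end{equation}
Hence $|V_\alpha|\le C\E_\alpha^{1/2}$ and
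$|\widetilde X|_N\le C_N(\varrho\,\E^{1/2}+|\tP|_{N-1})$. This proves the
first claim.

Subtract the equations for $\Psi'$ from those for $\Psi$ and apply $Z^\alpha$.
The nonlinearities are smooth functions of $U$, $dU$ and $dX$, with no
singular factors. In each product given by the chain rule, all factors but
one carry at most $m$ derivatives. So the result is the linearization at
$\Psi$, applied to $(\psi_\alpha,V_\alpha)$, up to terms bounded by
$C_N(|\tP|_N+|\err|_N)$. It remains to identify the terms with $N+1$
derivatives.

Because $\adj F=(\det F)F^{-1}$, a variation $\psi$ of $X$ changes $\D_aU$
to first order by
\[
(\D\cdot\psi)\nabla_aU-(\D_a\psi^b)\nabla_bU .
\]
It follows that
\begin{equation}\label{E:VEQ}
\big|\Lop V_\alpha-M^a(\D_a\psi^b_\alpha)\nabla_bU
+(\D\cdot\psi_\alpha)M^a\nabla_aU\big|\le C_N\big(|\tP|_N+|\err|_N\big).
\end{equation}
The same variation changes $J$ by $\D\cdot\psi$. We now treat the constraint
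$J=\mu$ and the equation $\partial_tX=vn$ in the same way. Neither contains
derivatives of $U$, so we obtain
\begin{equation}\label{E:DIV}
|\D\cdot\psi_\alpha|+|\partial_t\psi_\alpha|
\le C|V_\alpha|+C_N\big(|\widetilde X|_N+\Rem\big).
\end{equation}
The coefficient of $V_\alpha$ here is a first derivative of $J-\mu$ or of $vn$
with respect to $U$. In particular it does not depend on $N$.

By \eqref{E:GOOD},
\[
\Lop W_\alpha=\Lop V_\alpha-M^a(\D_a\psi^b_\alpha)\nabla_bU
-(\partial_t\psi^b_\alpha)\nabla_bU-\psi^b_\alpha\,\Lop\nabla_bU .
\]
We use \eqref{E:VEQ} for the first two terms, and then \eqref{E:NABLAU} and
\eqref{E:DIV}. This gives \eqref{E:COM}.
\end{proof}

\section{Energy Estimates up to the Singular Set}

Throughout this section, $\bar\Psi$ is a solution that forms a front
singularity at time $\bar T$. We choose $\epsilon_*=\epsilon_*(A)>0$ so that
$|d\theta|\le\epsilon_*$ and $\|\Psi\|_{C^2}\le A$ imply $|\D\theta|\le1/2$.
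A smooth function $\theta$ is \emph{admissible} if $\theta\ge\bar T/2$ and
$|d\theta|\le\epsilon_*$.

\subsection{The top-order estimate and the descent}

\begin{proposition}[\textbf{The main a priori estimate}]\label{P:APRIORI}
There is $m_0=m_0(A)\ge4$ with the following property. Let $\theta$ be
admissible, let $\Psi$ be $A$-controlled on $\M_\theta$, and let $m\ge m_0$.
Then $\|\Psi\|_{C^{m+1}(\M_\theta)}$ is bounded in terms of $m$, $A$,
$\|\Psi\|_{C^m(\M_\theta)}$ and $\|\Psi(0)\|_{C^{2m}}$. The bound does not
depend on $\theta$ or on $\min\mu$.
\end{proposition}

\begin{proof}
We apply Lemma~\ref{L:COM} with $\varrho:=\theta-t$, and with $\Psi'$ equal to
$\bar\Psi(0)$ for all $t$. Lemma~\ref{L:RAD} gives \eqref{E:HYP}, after
enlarging $A$ there. The error $\err$ is bounded with all its derivatives.
The equations bound $|\tP|_N$ at $t=0$ in terms of the datum, and we let $C_N$
depend on this bound.

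\emph{The top order.} Let $w:=\varrho^{2P+1}e^{-Kt}$, where $P\ge1$ is an
integer and $K\ge1$. As symmetric matrices,
\[
\partial_tw+M^a\D_aw\le-\big(P\varrho^{-1}+K\big)w ,
\]
because $|\D\theta|\le1/2$. Also
$\partial_t(w\varrho^{-2})\le-(P\varrho^{-1}+K)\,w\varrho^{-2}$. We integrate
\[
2w\,W_\alpha\cdot\Lop W_\alpha+2w\varrho^{-2}\psi_\alpha\cdot\partial_t\psi_\alpha
\]
by parts over $\M_\theta$ and sum over $\alpha$. There is no boundary term at
$t=\theta$, and the divergences of the vectorfields $\D_a$ are bounded by $C$.
By \eqref{E:COM} and Young's inequality,
\begin{equation}\label{E:EN}
\int_{\M_\theta}w\big[(P-C)\varrho^{-1}+K-C_N\big]\E
\le C_N+C_N\int_{\M_\theta}w\varrho^{-1}|\tP|_{N-1}^2 .
\end{equation}
We fix $P\ge C+1$. \emph{This choice does not depend on $N$.}

Since $\varrho^{2P}$ decreases in $t$, every smooth $f$ satisfies
\[
\int_0^\theta w\varrho^{-1}f^2\,dt
\le\frac2K\,\theta^{2P}f(0)^2
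+\frac4{K^2}\int_0^\theta w\varrho^{-1}(\partial_tf)^2\,dt .
\]
We apply this to $f=Z^\gamma\tP$ with $|\gamma|\le N-1$, and use the first
claim of Lemma~\ref{L:COM}. For large $K$, the last term of \eqref{E:EN} is
absorbed by the left side, up to a constant. We conclude that
\begin{equation}\label{E:TOP}
\int_{\M_\theta}\varrho^{2P}|\tP|_N^2\le C_N .
\end{equation}

\emph{The descent.} For $1\le j\le P$, Hardy's inequality gives
\[
\int_0^\theta\varrho^{2j-2}f^2\,dt
\le Cf(0)^2+C\int_0^\theta\varrho^{2j}(\partial_tf)^2\,dt .
\]
Using it $P$ times in \eqref{E:TOP}, we get
$\|\tP\|_{H^{N-P}(\M_\theta)}\le C_N$. The domains $\M_\theta$ are uniformly
Lipschitz, so Sobolev embedding bounds $\tP$ in $C^{N-P-d-1}$. Finally,
$N-P-d-1\ge m+1$ when $m\ge m_0:=P+d+4$.
\end{proof}

\subsection{Existence up to the singular set}

\begin{proposition}[\textbf{The perturbed solution is smooth up to $\mu=0$}]
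\label{P:EXIST}
There exist $A,\delta,\epsilon>0$ and $N_0$ with the following property.
For every datum with $\|\Psi(0)-\bar\Psi(0)\|_{C^{N_0}}\le\epsilon$, there is
a smooth array $\Psi^\sharp$ on $[0,\bar T+\delta]\times\Sigma$ such that:
\begin{enumerate}
\item[(a)] Each $C^k$ norm of $\Psi^\sharp$ is bounded in terms of finitely
many derivatives of the datum.
\item[(b)] If $\theta\le\bar T+\delta$ is admissible and $\mu^\sharp>0$ on
$\M_\theta$, then the solution exists on $\M_\theta$. It equals $\Psi^\sharp$
there and is $A$-controlled.
\end{enumerate}
\end{proposition}

\begin{proof}
Extend $\bar\Psi$ smoothly past $\bar T$, in any way. We can fix $A$ and
$\eta,\delta_1>0$ so that, for $\theta\le\bar T+\delta_1$, every solution with
$\mu>0$ that is $\eta$-close to $\bar\Psi$ in $C^2(\M_\theta)$ is
$A$-controlled. Let $\delta\le\min(\delta_1,\bar T/2)$. Call an admissible
$\theta\le\bar T+\delta$ \emph{good} if the solution exists on $\M_\theta$,
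with $\mu>0$, and satisfies the bootstrap assumption
\begin{equation}\label{E:BOOT}
\|\Psi-\bar\Psi\|_{C^{m_0}(\M_\theta)}\le\eta .
\end{equation}

Let $\theta$ be good. Proposition~\ref{P:APRIORI} bounds $\Psi-\bar\Psi$ in
$C^{m_0+1}(\M_\theta)$ by a constant $C_*$ that is independent of $\delta$ and
$\theta$. Choose $\delta$ with $2C_*\delta\le\eta/4$. Then choose $N_0\ge2m_0$
large and $\epsilon$ small, so that the solution exists on $[0,\bar T-\delta]$,
with $\mu>0$, and is $\eta/4$-close to $\bar\Psi$ in $C^{m_0}$ there. This is
possible by continuous dependence. Integrating in $t$ from $\bar T-\delta$
improves \eqref{E:BOOT} to $\eta/2$. Moreover, the constant $\bar T/2$ is good.

By induction on $m$, Proposition~\ref{P:APRIORI} bounds every $C^k$ norm of
$\Psi$, uniformly over good $\theta$. The solutions agree on overlaps by the
domain of dependence property. The supremum $\theta_*$ of the good functions
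is $\epsilon_*$-Lipschitz. On a Lipschitz domain, Stein's extension operator
\cite[Ch.~VI, Theorem~5]{St} is bounded on all the spaces $W^{k,\infty}$ at
once. Applying it to $\Psi-\bar\Psi$ on $\{0<t<\theta_*\}$ gives $\Psi^\sharp$
and (a).

To prove (b), we may assume $\theta>\bar T/2$. Let
$\theta_s:=\bar T/2+s(\theta-\bar T/2)$ for $s\in[0,1]$. The set of $s$ for
which $\theta_s$ is good is an interval containing $0$. It is open by local
existence and the improvement of \eqref{E:BOOT}. On each good
$\M_{\theta_s}$ we have $\mu=\mu^\sharp\ge\min_{\M_\theta}\mu^\sharp>0$. So the
interval is also closed, by the continuation criterion of
Subsect.~\ref{SS:LOCAL}.
\end{proof}

\section{Solving Away from the Singular Set}

Let $B_\ell$ be a coordinate ball of radius $\ell$, let $\theta$ be smooth on
its closure, and let $s$ denote either $t-\theta$ or $\theta-t$.

\begin{proposition}[\textbf{Correcting a flat error}]\label{P:FLAT}
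Let $\Psi'$ be smooth on $\{0\le s\le s_0\}$ over $\overline{B_\ell}$. Assume
that its errors in the evolution equations and in \eqref{E:CON} are flat at
$s=0$, and that
\[
|\D'\theta|\le\tfrac13,\qquad |(F')^{-1}|\le A/s .
\]
Then for some $\Lambda,\delta>0$ there is a unique solution $\Psi$ on
\[
\mathcal K:=\{0\le s\le\delta,\ \sigma\in B_{\ell-\Lambda s}\}
\]
such that $\Psi-\Psi'$ is flat at $s=0$. It is regular for $s>0$.
The numbers $\Lambda,\delta$ and the $C^k$ norms of $\Psi$ are uniform when
$\Psi'$ and $\theta$ range over bounded subsets of $C^\infty$, with
$A,s_0,\ell$ fixed.
\end{proposition}

\begin{proof}
The equations are invariant under $(t,\varphi)\mapsto(-t,-\varphi)$, so we may
take $s=t-\theta$.

\emph{Approximate solutions.} The hypotheses give $|\mu'|\ge cs^{d+1}$ for
small $s$. A flat function remains flat when divided by powers of $s$.
Hence $(t,X')$ is a timelike immersion for small $s>0$, and its true normal and
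normal speed differ from $n'$ and $v'$ by flat functions. For small
$\varepsilon>0$, the hypersurface $\{s=\varepsilon\}$ is spacelike in it.

Let $\Psi^\varepsilon$ be the membrane that is tangent to $(t,X')$ along
$\{s=\varepsilon\}$. We label its normal trajectories by requiring
$X^\varepsilon=X'$ there, and take the branch of $\varphi^\varepsilon$ near
$\varphi'$. On $\{s=\varepsilon\}$, the difference
$\tP:=\Psi^\varepsilon-\Psi'$ and its tangential derivatives are
$O(\varepsilon^L)$ for every $L$. In the coordinates $(s,\sigma)$, the
coefficient of $\partial_s$ in $\Lop$ is $I-M^a\D_a\theta$, which is uniformly
positive definite. So the equations show that all derivatives of $\tP$ are
$O(\varepsilon^L)$ on $\{s=\varepsilon\}$.

\emph{Uniform estimates.} Let $m:=d+3$, and make the bootstrap assumption
$|\tP|_m\le s^2$ on a part $\{\varepsilon\le s\le s_1\}$ of $\mathcal K$.
For small $\delta$ this gives $|F^{-1}|\le2A/s$ and $|\D\theta|\le1/2$.
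Thus Lemma~\ref{L:COM} applies with $\varrho=s$. Set
\[
\mathcal I(s):=\int_{B_{\ell-\Lambda s}}\Big(\sum_{|\alpha|=N}
\big[W_\alpha\cdot(I-M^a\D_a\theta)W_\alpha+s^{-2}|\psi_\alpha|^2\big]
+|\tP|_{N-1}^2\Big)\,d\sigma .
\]
We choose $\Lambda$ so large that the flux through the lateral boundary has
the favorable sign, and we take $\Lambda\delta\le\ell/2$. The energy identity
and Lemma~\ref{L:COM} give, for every $L$,
\begin{equation}\label{E:FUCHS}
\frac{d\mathcal I}{ds}\le\frac{C_N}{s}\,\mathcal I+C_{N,L}\,s^L .
\end{equation}
The last term comes from $\err$. For $L>C_N$ it follows that
\[
\mathcal I(s)\le(s/\varepsilon)^{C_N}\mathcal I(\varepsilon)+C_{N,L}\,s^L
\le C_{N,L}\,s^L ,
\]
uniformly in $\varepsilon$. Sobolev embedding on the slices gives
$|\tP|_{N-d}\le C_{N,L}\,s^{L/2}$, and $N-d\ge m+1$. For small $\delta$ this
improves the bootstrap assumption. Hence $\Psi^\varepsilon$ exists on
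$\mathcal K\cap\{s\ge\varepsilon\}$, with $\delta$ independent of
$\varepsilon$.

Repeating the estimate with $m+1,m+2,\dots$ in place of $m$ gives
$|\tP|_k\le C_{k,L}\,s^L$ on the same region, for all $k$ and $L$. A
subsequence of the $\Psi^\varepsilon$ converges to the desired solution. All
constants depend on $\Psi'$ and $\theta$ only through finitely many norms.

\emph{Uniqueness.} Use a second such solution in place of $\Psi'$. Then
$\err=0$, and \eqref{E:FUCHS} gives
$\mathcal I(s)\le(s/\varepsilon)^{C_N}\mathcal I(\varepsilon)$. The right side
tends to $0$ with $\varepsilon$, because the difference is flat.
\end{proof}

\section{The Main Theorems}

\subsection{Stable formation of the singularity}

\begin{theorem}[\textbf{Front singularities are stable}]\label{T:STABLE}
Let $d\ge1$, and let $\bar\Psi(0)$ form a front singularity at time $\bar T$.
There are $N_0$ and $\epsilon>0$ such that every datum with
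$\|\Psi(0)-\bar\Psi(0)\|_{C^{N_0}}\le\epsilon$ forms a front singularity.
The lifespan $T_*$ and the terminal state $\Psi(T_*)\in C^\infty$ depend
continuously on the datum in $C^\infty$.

The singular set $\mathcal S$ is nonempty, and
$\max_i|\kappa_i|\le C(T_*-t)^{-1}$. For each $\sigma\in\mathcal S$,
\begin{equation}\label{E:RATE}
|v(T_*,\sigma)|=1,\qquad
\lim_{t\uparrow T_*}(T_*-t)\max_i|\kappa_i(t,\sigma)|=1 .
\end{equation}
The membrane stays regular at the other points of $\{T_*\}\times\Sigma$.
\end{theorem}

\begin{proof}
Let $\delta$ and $\Psi^\sharp$ be as in Proposition~\ref{P:EXIST}, and let
$\delta'<\min(\delta/5,r_0/3)$. By the continuation criterion, $\bar\mu$
vanishes somewhere at time $\bar T$. By \eqref{E:MURAD} and
Lemma~\ref{L:RAD}, $\bar\Psi$ has a radius with $|r|\le2\delta'$ at time
$\bar T-\delta'$. If $\epsilon$ is small, then $\Psi$ is regular up to that
time and has a radius with $|r|\le3\delta'$ there.

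Suppose that $\mu^\sharp>0$ on $[0,T]\times\Sigma$, where
$\bar T-\delta'\le T\le\bar T+\delta$. Proposition~\ref{P:EXIST}(b) and
\eqref{E:RAD} give $T\le\bar T+5\delta'$. So $\mu^\sharp$ has a first zero, at
a time $T_*\in[\bar T-\delta',\bar T+5\delta']$.

The solution exists on $[0,T_*)$, where it equals $\Psi^\sharp$ and has front
constant at most $A$. It therefore extends smoothly to $t=T_*$, and $(X,n)$ is
an immersion there. At a zero of $\mu$ we have $|v|=1$, and some radius
vanishes. Thus $T_*$ is the lifespan. The curvature bound and \eqref{E:RATE}
follow from Lemma~\ref{L:RAD}.

Since $\delta'$ is arbitrary, $T_*\to\bar T$ as the data converge to
$\bar\Psi(0)$. The solutions converge on $[0,\bar T-\delta']$ for every
$\delta'$, and they obey the uniform bounds of
Proposition~\ref{P:EXIST}(a). Hence $\Psi(T_*)\to\bar\Psi(\bar T)$ in
$C^\infty$. The same reasoning applies with any of the nearby solutions as the
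reference.
\end{proof}

\subsection{The generic singularity}

\begin{theorem}[\textbf{Nondegenerate singularities are generic}]
\label{T:GENERIC}
Among the data that form a front singularity, those whose singularity is
nondegenerate are open and dense in the $C^\infty$ topology.

Let $\sigma_*$ be a nondegenerate singular point. Take Cartesian coordinates
centered at $X(T_*,\sigma_*)$, with $z$ along $n$ and $x$ along
$dn(\ker dX)$.Then near $\sigma_*$ the terminal membrane meets the $(x,z)$-plane in a curve
\begin{equation}\label{E:PROFILE}
z=c\,v(T_*,\sigma_*)\,|x|^{4/3}\,(1+o(1)),\qquad c>0 .
\end{equation}
\end{theorem}

\begin{proof}
Openness follows from the continuity of the terminal state, since the minimum
of $\mu(T_*,\cdot)$ is always $0$. Now let $\Psi$ form a front singularity, and
let $\sigma_*\in\mathcal S$ have corank $k$. Reversing the orientation and the
signs of $n$ and $\varphi$ if necessary, we assume $v(T_*,\sigma_*)=-1$.

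\emph{Step 1: a generating function.} Choose Cartesian coordinates
$(x,y,z)\in\R^k\times\R^{d-k}\times\R$ centered at $X(T_*,\sigma_*)$, such
that $n$ points along the $z$-axis and the image of $dX$ is the $y$-space.
By \eqref{E:NF}, $dn$ maps $\ker dX$ onto the $x$-space. Write $n$ as a
positive multiple of $(p,q,1)$. Then $(p,y)$ are coordinates near $\sigma_*$,
ranging over a fixed small ball $B$, for all $t$ near $T_*$.

Let $S:=z+p\cdot x$. The constraint $n\cdot dX=0$ says that
$dS=x\cdot dp-q\cdot dy$, so
\begin{equation}\label{E:GEN}
x=S_p,\qquad q=-S_y,\qquad z=S-p\cdot S_p .
\end{equation}
Conversely, any function $S(p,y)$ defines through \eqref{E:GEN} a pair $(X,n)$
with $n\cdot dX=0$. Moreover, $J$ is a smooth nonvanishing multiple of
$\det S_{pp}$.

At $(T_*,\sigma_*)$ we have $dx=0$ and $\partial_tdx=-dp$. Let $S^\tau$ be the
generating function at time $T_*-\tau$. Then $S^\tau_{pp}=\tau I+O(\tau^2)$ at
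$\sigma_*$. That state is regular, so $S^\tau_{pp}>0$ on all of $B$.

If the singularity is nondegenerate, then $k=1$, and the terminal generating
function satisfies $S(p,0)=c_1p^4+O(p^5)$ with $c_1>0$. By \eqref{E:GEN},
$x\sim4c_1p^3$ and $z\sim-3c_1p^4$ on $\{y=0\}$. This proves
\eqref{E:PROFILE}.

\emph{Step 2: nearby nondegenerate terminal states.} Fix nonnegative cutoffs
$\zeta,\zeta'\in C_c^\infty(B)$, with $\zeta=1$ near the center and
$\zeta'=1$ near the support of $\zeta$. Let
\[
S^{(1)}:=S^\tau-\tfrac12\lambda\,\zeta\,|p|^2 ,
\]
where $\lambda>0$ is the smallest number for which $S^{(1)}_{pp}$ degenerates
somewhere. By Step 1, $\lambda\le2\tau$ for small $\tau$. Choose a degenerate
point $(p_1,y_1)$ and a unit null vector $\mathbf e$ there. With
$\hat p:=p-p_1$ and $\hat y:=y-y_1$, let
\[
S^{(2)}:=S^{(1)}+\lambda'\zeta'
\big(|\hat p|^4+|\hat y|^2|\hat p|^2+|\hat p|^2-(\mathbf e\cdot\hat p)^2\big).
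\]
The Hessian in $p$ of the expression in parentheses is at least
\[
2\big(|\hat p|^2+|\hat y|^2\big)I+2\,(I-\mathbf e\otimes\mathbf e),
\]
with equality at $(p_1,y_1)$. Take $\lambda'\in(0,\tau)$ small enough. Then
$S^{(2)}_{pp}$ is positive definite except at $(p_1,y_1)$. Its kernel there is
spanned by $\mathbf e$, and
$\det S^{(2)}_{pp}\ge c(|\hat p|^2+|\hat y|^2)$ nearby.

Define a state $\Psi^\tau$ from $\Psi(T_*-\tau)$ as follows. Replace $S^\tau$
by $S^{(2)}$, keep $h$ and the map $\sigma\mapsto(p,y)$, and put
$\varphi:=-\arccos J$ on $B$. This state is smooth and satisfies
\eqref{E:CON}. Its function $\mu$ is nonnegative, with a single zero, which is
nondegenerate and of corank one. Furthermore, $\Psi^\tau\to\Psi(T_*)$ in
$C^\infty$ as $\tau\to0$.

We also need a sign condition. The segment from $S^\tau$ to $S^{(2)}$ consists
of regular states, apart from its endpoint. Along it the angles $\beta_i$
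change by $o(1)$ as $\tau\to0$, and no radius changes sign through $0$.
By Lemma~\ref{L:RAD} applied at time $T_*-\tau$, the radii of $\Psi^\tau$
therefore satisfy
\begin{equation}\label{E:SIGN}
vr\le0\ \text{ and }\ |v|\ge\tfrac12\qquad\text{whenever }|r|\le r_0/2 .
\end{equation}

\emph{Step 3: solving backward.} Prescribe the state $\Psi^\tau$ at $t=T_*$.
The evolution equations determine all its time derivatives. Borel's lemma
gives a smooth $\Psi'$ with this Taylor series. The Taylor coefficients are
bounded in each $C^j$, uniformly in $\tau$. We can therefore use the same
cutoffs for all $\tau$, and the family $\Psi'$ is bounded in $C^\infty$. By
Lemma~\ref{L:CON}, all the errors of $\Psi'$ are flat at $s:=T_*-t=0$.

In the bases \eqref{E:NF} for $\Psi^\tau$, the component of $dX'\,\xi_i$ in
$n^\perp$ equals
\[
(\sin\beta_i-sv\cos\beta_i)\,e_i+O(s^2).
\]
By \eqref{E:SIGN}, $|dX'\,\xi|\ge cs|\xi|$ for small $s$, uniformly in $\tau$.
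Since $n'\cdot dX'$ and $|n'|^2-1$ are flat, we get $|(F')^{-1}|\le A/s$.

Apply Proposition~\ref{P:FLAT} on finitely many balls, and patch the results
by uniqueness. This gives solutions on $[T_*-\delta,T_*]\times\Sigma$, with
$\delta$ independent of $\tau$. They are regular for $t<T_*$, end at
$\Psi^\tau$, and are bounded in $C^\infty$. Any limit of them as $\tau\to0$ has
the same Taylor series at $T_*$ as $\Psi$, so it equals $\Psi$ by the
uniqueness in Proposition~\ref{P:FLAT}.

In particular the states at time $T_*-\delta$ converge to the regular state
$\Psi(T_*-\delta)$. By continuous dependence, the solutions extend back to
$t=0$ for small $\tau$, and their data converge to $\Psi(0)$. Each of these
data forms a nondegenerate singularity.
\end{proof}

\subsection{Continuation through the singularity}

\begin{theorem}[\textbf{Unique smooth continuation}]\label{T:CONT}
Let a datum form a front singularity at which every singular point has corank
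one. Then for some $\delta>0$ it launches a unique smooth solution of
\eqref{E:SYS} and \eqref{E:CON} on $[0,T_*+\delta]\times\Sigma$. The set
$\{\mu=0\}$ is a smooth hypersurface on which $|v|=1$. Away from it, $(t,X)$
is a timelike immersion with vanishing mean curvature.

If the singularity is nondegenerate, then for $T_*<t\le T_*+\delta$ the set
$\{\mu(t,\cdot)=0\}\subset\Sigma$ is a $(d-1)$-sphere of diameter comparable to
$(t-T_*)^{1/2}$.
\end{theorem}

\begin{proof}
Apply Proposition~\ref{P:EXIST} with the given solution as the reference.
By \eqref{E:MURAD} and \eqref{E:RAD}, $\mu\approx T_*-t$ along the trajectory
of each singular point. So $\partial_t\mu^\sharp<0$ there. Also
$d\mu^\sharp=0$ there, because $\mu(T_*,\cdot)\ge0$. Near
$\{T_*\}\times\mathcal S$, the zero set of $\mu^\sharp$ is therefore a smooth
graph $t=T(\sigma)$, with $T\ge T_*$, and with $dT=0$ on $\mathcal S$.

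For small $\delta_2>0$, let $\theta_0:=\min(T,T_*+\delta_2)$, and set
$\theta_0:=T_*+\delta_2$ where $T$ is not defined. This function is
$\epsilon_*/2$-Lipschitz, and $\mu^\sharp>0$ below its graph. It is a uniform
limit of smaller admissible functions. By Proposition~\ref{P:EXIST}(b),
$\Psi^\sharp$ is a solution on $\M_{\theta_0}$.

Hence the errors of $\Psi^\sharp$ are flat on $\{t=T(\sigma)\}$ near
$\mathcal S$. We also have $|\D^\sharp T|\le1/3$ there, and
\[
|(F^\sharp)^{-1}|\le C|J^\sharp|^{-1}\le C|t-T|^{-1}.
\]
Apply Proposition~\ref{P:FLAT}, with $s=t-T$, on finitely many balls covering
$\mathcal S$. The resulting solutions agree on overlaps and match $\Psi^\sharp$
to infinite order at $t=T$. Their domains cover
$\{T(\sigma)\le t\le T_*+\delta\}$ if $\delta$ is small. This proves existence.

Another smooth solution with the same datum agrees with ours below the graph of
$\theta_0$, by the regular theory. The difference is then flat at $t=T$, so it
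vanishes by Proposition~\ref{P:FLAT}. The last assertion is the Morse lemma
for $T$.
\end{proof}

\begin{remark}[\textbf{No energy or momentum is lost}]
Use coordinates in which the energy density $e^hd\sigma$ is Lebesgue measure.
At regular points, both sides of
\[
\partial_t^2X=\partial_i\big((\det g)\,g^{ij}\partial_jX\big)
\]
equal $\mu\nabla\mu-\mu^2Hn$. This is the polynomial form of the membrane
equation \cite{Ho}, and it expresses the conservation of momentum.
By continuity, it holds across the singular set. So does the energy identity
$|\partial_tX|^2+\det g=1$.
\end{remark}

\begin{corollary}[\textbf{The sphere and the graph equation}]
\label{C:EXAMPLES}
Let $d\ge2$.
\begin{enumerate}
\item Every datum close enough, in some $C^{N_0}$, to the round sphere at rest
forms a front singularity. For an open and dense set of these data the
membrane does not collapse to a point. Instead it becomes singular at exactly
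one point, has the profile \eqref{E:PROFILE}, and continues uniquely as in
Theorem~\ref{T:CONT}.
\item There is a nonempty open set of smooth periodic data for \eqref{E:GRAPH}
whose solutions have a finite lifespan $T_*$. For these solutions
$\partial\Phi$ stays bounded, while
$\|\nabla^2_x\Phi(t)\|_{L^\infty}\approx(T_*-t)^{-1}$ near $T_*$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply the three theorems to the solutions of Subsect.~\ref{SS:EX}. In the
second case, take $\eta$ in \eqref{E:BOOT} so small that $n^{d+1}\ge c>0$.
For $t<T_*$ the horizontal projection of $X(t,\cdot)$ is then a local
diffeomorphism of degree one between tori, so the membrane is a graph.
Its derivatives $\partial_t\Phi=v/n^{d+1}$ and $\partial_j\Phi=-n^j/n^{d+1}$ are
bounded. Hence $|\nabla_x^2\Phi|$ is comparable to $\max_i|\kappa_i|$.
\end{proof}

\appendix
\section{Extending the Results to the Chaplygin Gas}\label{A:CHAP}

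Consider the compressible Euler equations on a flat torus $\mathbb T^d$:
\begin{equation}\label{E:CHAP}
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad
\rho(\partial_tu+u\cdot\nabla u)+\nabla p=0,\qquad p=-1/\rho .
\end{equation}
For $d=1$, blowup of the density was studied by Kong, Wei and Zhang
\cite{KWZ}. Irrotational solutions are related to membranes \cite{BH}, but we
do not assume irrotationality.

Let $X$ be the flow map. Set $\mu:=1/\rho$ along the flow,
$e^h:=\rho(0,\cdot)$ and $F:=dX$. Define $J:=e^{-h}\det F$ and
$\D_a:=e^{-h}(\adj F)^i_a\partial_i$. Then \eqref{E:CHAP} becomes
\begin{equation}\label{E:CHAPL}
\partial_tX=u,\qquad \partial_tu=\D\mu,\qquad \partial_t\mu=\D\cdot u,\qquad
J=\mu .
\end{equation}

\begin{theorem}[\textbf{Stable blowup of the density}]
Let $(\bar X,\bar u,\bar\mu)$ be a smooth solution of \eqref{E:CHAPL} on
$[0,\bar T]\times\mathbb T^d$. Assume that $\bar\mu>0$ for $t<\bar T$, that
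$\bar\mu(\bar T,\cdot)$ has a zero, and that $\partial_t\bar\mu<0$ at all its
zeros. Then every smooth datum close enough in some $C^{N_0}$ launches a
solution with the same properties, for a time $T_*$ near $\bar T$.
In particular, $u$ stays bounded and
$\|\rho(t)\|_{L^\infty}\approx(T_*-t)^{-1}$.
\end{theorem}

\begin{proof}
With $U:=(-\mu,u,h)$, system \eqref{E:CHAPL} has the form \eqref{E:LOP}, and
$\partial_tX$ and $\mu$ are smooth functions of $U$. These facts and the
constraint $J=\mu$ are all that Lemma~\ref{L:COM} uses. The acoustic metric is
$-\mu^2dt^2+|dX|^2$, and the local theory of Subsect.~\ref{SS:LOCAL} holds
because \eqref{E:CHAP} is symmetric hyperbolic.

It remains to replace Lemma~\ref{L:RAD}. For small $\eta$ and $\delta_1$,
assumption \eqref{E:BOOT} implies that $\partial_t\mu\le-c$ wherever
$\mu\le c$. If $\mu>0$ on $\M_\theta$, it follows that $\mu\ge c'(\theta-t)$.
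Hence $|F^{-1}|\le C/\mu\le C/(\theta-t)$. So
Propositions~\ref{P:APRIORI} and \ref{P:EXIST} hold with the same proofs.
The proof of Theorem~\ref{T:STABLE} now applies, with $\mu$ in place of the
small radius.
\end{proof}

The hypotheses hold, for example, for the plane symmetric solution given in the
mass coordinate $\sigma$ by $\mu=1-2\cos\sigma\sin t$ and
$u^1=-2\sin\sigma\cos t$. For this solution $\bar T=\pi/6$.

\end{document}
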